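\documentclass[11pt, a4paper, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[hmarginratio=1:1,textwidth=6truein]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\sx}{\mathrm{x}}
\newcommand{\sy}{\mathrm{y}}
\newcommand{\db}{\bar\partial}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}_\alpha}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Tr}{Tr}
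\DeclareMathOperator{\dist}{dist}

\title{Fractional exclusion for anyons in a magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that ideal anyons with statistics parameter $0<\alpha\le1$, in a constant magnetic field that opposes their fluxes, obey Haldane's fractional exclusion principle with parameter exactly $\alpha$. In any simply connected container the number of many-body states below the cyclotron gap is at most Haldane's binomial coefficient, and each missing flux quantum costs at least one cyclotron energy. The gas is therefore incompressible at filling factor $1/\alpha$. At low temperature its pressure, in the thermodynamic limit and with all Landau levels retained, is the one predicted by Dasni\`eres de Veigy and Ouvry and by Wu, up to an exponentially small error.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
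\tableofcontents

\section{Introduction}\label{sec:intro}

The statistics of identical quantum particles can be described in two ways: by the phase that the wave function acquires when two particles are interchanged, or by the number of particles that fit into a one-particle state. For bosons and fermions each description determines the other. In the plane the exchange phase may be any number $e^{i\pi\alpha}$ \cite{LM,GMS,Wil}, and the particles are then called anyons. Their eigenfunctions are not built from one-particle states, and it is far from clear what remains of the Pauli principle. On the side of exclusion, Haldane \cite{Hal} proposed an interpolation in which each added particle uses up a fraction $\alpha$ of a state, so that $N$ particles sharing $\Phi$ one-particle states have
\begin{equation}\label{eq:haldane}
	\binom{\Phi+(1-\alpha)(N-1)}{N}
\end{equation}
states at their disposal. The resulting thermodynamics was worked out by Wu \cite{Wu}. To connect exchange with exclusion rigorously is one of the basic problems in the theory of the anyon gas; see the review \cite{Lun}.

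The rigorous work on this problem has followed the local method of Dyson and Lenard \cite{DL}. Lundholm and Solovej \cite{LSo1} proved Hardy and Lieb--Thirring inequalities for ideal anyons. Larson and Lundholm \cite{LL} treated fluxes of finite size and showed that the energy per particle of the ideal gas at density $\bar\varrho$ is at least of order $\alpha_*\bar\varrho$. Here $\alpha_*=1/q$ if $\alpha$ is a reduced fraction with odd numerator and denominator $q$, and $\alpha_*=0$ otherwise. Lundholm and Seiringer \cite{LSe} replaced $\alpha_*$ by $\alpha\in[0,1]$, and Girardot and Rougerie \cite{GR} proved a Lieb--Thirring inequality for extended anyons. These bounds show that anyons exclude one another, but their constants do not identify an exclusion parameter. Moreover, the Hardy inequalities lose their strength in a large magnetic field \cite[Section~4]{LL}.

It is precisely in a large magnetic field that an exact answer has been predicted. If $0\le\alpha\le1$ and the field opposes the statistical fluxes, there is an explicit family of lowest Landau level states, and counting them on a disk or a sphere gives \eqref{eq:haldane} with $\Phi$ essentially the number of flux quanta \cite{JC,LO}. Dasni\`eres de Veigy and Ouvry \cite{DO} kept only these states, used a harmonic regulator in place of a container, and found the equation of state
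\begin{equation}\label{eq:eos}
	\beta P=\frac{B}{2\pi}\ln\Bigl(1+\frac{\nu}{1-\alpha\nu}\Bigr),
	\qquad \nu=\frac{2\pi\bar\varrho}{B},
\end{equation}
relating the pressure $P$, the inverse temperature $\beta$ and the filling factor $\nu$. They concluded that the gas becomes incompressible at $\nu=1/\alpha$; see also \cite{MZ,Wu,Ouv}. The derivation assumes that the remaining states, most of which are unknown already for three particles, can be discarded. The evidence for this was a gap observed in few-body and semiclassical calculations. Even a gap that is uniform in $N$ would not suffice, since the excitation energy is proportional to the volume at any positive temperature.

In this paper we prove these predictions for the full many-anyon Hamiltonian and every $0<\alpha\le1$, rational or not. The central estimate is the exclusion bound
$$
	E_N\ \ge\ NB+2B\,(\alpha N-\Phi)_+
$$
for the ground-state energy in a simply connected container pierced by $\Phi$ flux quanta. The threshold $\alpha N=\Phi$, where the average statistical field cancels the external one, is sharp.

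\subsection{The model}

We identify $\bx_j\in\R^2$ with $z_j\in\C$ and write $(x,y)^\perp=(-y,x)$. Throughout, $0\le\alpha\le1$ and $B>0$. In the bosonic magnetic gauge the momentum of particle $j$ is
$$
	D_j:=-i\nabla_j+\alpha\sum_{k\ne j}\frac{(\bx_j-\bx_k)^\perp}{|\bx_j-\bx_k|^2}-\frac B2\,\bx_j^\perp .
$$
For an open set $\Omega\subseteq\R^2$, let $H_N(\Omega)$ be the Friedrichs extension in $L^2_{\mathrm{sym}}(\Omega^N)$ of $\sum_jD_j^2$, defined on smooth symmetric functions with compact support in $\Omega^N$ away from the diagonals $\bx_j=\bx_k$. This is the usual Hamiltonian of ideal anyons with Dirichlet boundary conditions \cite{LSo2}. We denote the bottom of its spectrum by $E_N(\Omega)$. In our units the one-particle Landau levels are $B,3B,5B,\ldots$, so the cyclotron energy is $2B$. The spectrum is $2$-periodic in $\alpha$ and invariant under $(\alpha,B)\mapsto(-\alpha,-B)$. Thus our assumptions cover every exchange phase, for one orientation of the field.

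The number of flux quanta through a bounded $\Omega$, and the integer that enters \eqref{eq:haldane}, are
$$
	\Phi:=\frac{B|\Omega|}{2\pi},\qquad
	M_N(\Phi):=\bigl\lfloor\Phi+(1-\alpha)(N-1)\bigr\rfloor .
$$
With $Q_L:=(0,L)^2$, the grand partition function and the pressure are
$$
	\Xi(\Omega):=\sum_{N\ge0}e^{\beta\mu N}\Tr e^{-\beta H_N(\Omega)},\qquad
	P(\beta,\mu):=\lim_{L\to\infty}\frac{\ln\Xi(Q_L)}{\beta L^2},
$$
where the term $N=0$ equals $1$. The limit exists in $[0,\infty]$; see Section~\ref{sec:decoupling}.

\subsection{Main bounds}

We begin with the spectrum in the whole plane.

\begin{proposition}[\textbf{Cyclotron gap}]\label{prop:gap}\mbox{}\\
For every $N\ge1$ the lowest eigenvalue of $H_N(\R^2)$ is $NB$. Its eigenspace $\cL_N$ consists of the square-integrable functions
\begin{equation}\label{eq:LLL}
	F(z_1,\ldots,z_N)\prod_{j<k}|z_j-z_k|^\alpha\,e^{-B\sum_j|z_j|^2/4}
\end{equation}
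with $F$ entire and symmetric. The next point of the spectrum is $(N+2)B$.
\end{proposition}

The proof is to multiply by the Vandermonde determinant and apply H\"ormander's $L^2$-estimate \cite{Hor}. This device is not ours. It was recently used to prove Poincar\'e inequalities for the classical Coulomb gas, by Chafa\"\i\ \cite{Cha} at the temperature corresponding to $\alpha=1$ and by Boursier and Lebl\'e \cite{BL} in the range corresponding to $\alpha\le1$. By itself it controls an energy of order $B$. The theorems below concern energies of order $NB$, and to our knowledge they are new for every $0<\alpha<1$.

\begin{theorem}[\textbf{Fractional exclusion principle}]\label{thm:exclusion}\mbox{}\\
Let $\Omega$ be a bounded simply connected domain and $N\ge1$. Then
\begin{equation}\label{eq:exclusion}
	E_N(\Omega)\ \ge\ NB+2B\bigl(N-M_N(\Phi)\bigr)_+\ \ge\ NB+2B(\alpha N-\Phi)_+,
\end{equation}
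and $H_N(\Omega)$ has at most $\binom{M_N(\Phi)}{N}$ eigenvalues strictly below $(N+2)B$.

Conversely, given $\alpha>0$ and $0<\eps<1$ there are $c,\Phi_0>0$ such that, if $\Omega$ is a disk with $\Phi\ge\Phi_0$, then for every $N\ge1$ the operator $H_N(\Omega)$ has at least $\binom{M_N((1-\eps)\Phi)}{N}$ eigenvalues in $[NB,\,NB+Be^{-c\Phi}]$.
\end{theorem}

Eigenvalues are counted with multiplicity. For the homogeneous gas, the theorem implies that the chemical potential jumps at filling $1/\alpha$.

\begin{theorem}[\textbf{Incompressibility}]\label{thm:plateau}\mbox{}\\
Let $0<\alpha\le1$, and let $N,L\to\infty$ with $2\pi N/(BL^2)\to\nu\in(0,\infty)$. Then
\begin{align*}
	\lim\, E_N(Q_L)/N&=B &&\text{if }\nu<1/\alpha,\\
	\liminf\, E_N(Q_L)/N&\ge B+2B(\alpha-1/\nu) &&\text{if }\nu>1/\alpha .
\end{align*}
If $B<\mu<(1+2\alpha)B$ and $N_L$ minimizes $N\mapsto E_N(Q_L)-\mu N$, then
\begin{equation}\label{eq:plateau}
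	\lim_{L\to\infty}\frac{N_L}{L^2}=\frac{B}{2\pi\alpha}.
\end{equation}
\end{theorem}

Thus $2\pi\,\partial\bar\varrho/\partial B=1/\alpha$ on an open region of the $(\mu,B)$-plane. This is a Hall plateau of height $1/\alpha$ in the sense of St\v reda's formula \cite{Str}.

To state our result at positive temperature, let $\alpha>0$ and define $w=w(s)>0$ and $\cP(s)$ for $s\in\R$ by
\begin{equation}\label{eq:wu}
	w^\alpha(1+w)^{1-\alpha}=e^{-s},\qquad \cP(s):=\ln(1+1/w).
\end{equation}
Differentiation gives
\begin{equation}\label{eq:wu-der}
	\cP'(s)=\frac1{w+\alpha}\le\frac1\alpha,\qquad
	0<\cP''(s)=\frac{w(1+w)}{(w+\alpha)^3}\le\frac1{\alpha^2}.
\end{equation}
The function $1/(w+\alpha)$ is the Haldane--Wu distribution, which interpolates between those of Bose--Einstein and Fermi--Dirac.

\begin{theorem}[\textbf{Equation of state}]\label{thm:eos}\mbox{}\\
Let $0<\alpha\le1$ and $0<\delta\le1$. There is $b_0=b_0(\alpha,\delta)$ such that, whenever
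$$
	\beta B\ge b_0\qquad\text{and}\qquad \mu\le\bigl(1+2\alpha(1-\delta)\bigr)B,
$$
we have, with $s=\beta(\mu-B)$,
\begin{equation}\label{eq:pressure}
	0\ \le\ \frac{2\pi}{B}\,\beta P(\beta,\mu)-\cP(s)\ \le\ e^{-\delta\beta B/4}.
\end{equation}
Moreover, if $\bar\varrho$ is either one-sided derivative of $P$ with respect to $\mu$, then
\begin{equation}\label{eq:density}
	\Bigl|\frac{2\pi\bar\varrho}{B}-\frac1{w(s)+\alpha}\Bigr|\ \le\ 2\alpha^{-2}e^{-\delta\beta B/10}.
\end{equation}
The lower bound in \eqref{eq:pressure} holds for all $\beta>0$ and $\mu\in\R$.
\end{theorem}

Eliminating $w$ between the main terms gives \eqref{eq:eos}. Note that the thermodynamic limit is taken first, at fixed $\beta$ and $B$.

Let us say what is not proved here. The coefficient $2B$ in \eqref{eq:exclusion} and the endpoint $(1+2\alpha)B$ are optimal at $\alpha=1$, but we do not claim this for $\alpha<1$. Our results do not determine the energy at $B=0$. Nor do they cover the other orientation of the field, which amounts to $1<\alpha<2$. There Proposition~\ref{prop:gap} fails, since two anyons have the eigenvalue $2B+2B(2-\alpha)$.

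The idea behind the proofs is to regard an anyon as a fermion that carries a flux $1-\alpha$ \emph{parallel} to the external field. These fluxes enter through a plurisubharmonic weight, so they can only increase the curvature of the underlying line bundle. Applying $\partial/\partial\bar z_j$ to an eigenfunction then lowers its energy by at least $2B$, at the price of singling out particle $j$. The other particles are still fermions with a plurisubharmonic weight, and the step can be repeated. This yields both \eqref{eq:exclusion} and a bound on the number of excited states.

Differentiating eigenfunctions is a classical use of the Bochner--Kodaira identity, and an induction on the particle number was used in \cite{LNWY} to compare charge and neutral gaps. For the different problem of electrons projected to the lowest Landau level, density bounds for Laughlin-type states were proved in \cite{LRY}, and the gap for Haldane's pseudopotential at filling $1/3$ in \cite{OAI}; see also \cite{SK}. We do not use these results.

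Section~\ref{sec:LLL} contains the proof of Proposition~\ref{prop:gap} and the trial states. In Section~\ref{sec:pauli} we prove a Pauli principle for plurisubharmonic weights, and in Section~\ref{sec:local} we transfer it to anyons. Section~\ref{sec:gas} treats the thermodynamic limit.

\section{The lowest Landau level}\label{sec:LLL}

When we localize the gas, some particles will act on the others as fixed fluxes. We therefore allow a finite set $Y\subset\R^2$ and add $\alpha\sum_{y\in Y}(\bx_j-y)^\perp/|\bx_j-y|^2$ to $D_j$. Put
$$
	\Pi:=\prod_{j<k}(z_j-z_k)\prod_{j}\prod_{y\in Y}(z_j-y),\qquad
	W:=\frac B4\sum_j|z_j|^2-\alpha\ln|\Pi| .
$$
By a \emph{test function} we mean a symmetric element of $C_c^\infty(\Omega^N\setminus\{\Pi=0\})$. The corresponding Friedrichs operator is $H_N(\Omega;Y)$, and its grand partition function is $\Xi(\Omega;Y)$. We write $\partial_j=\partial/\partial z_j$, $\db_j=\partial/\partial\bar z_j$ and
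$$
	\cE[\Psi]:=\sum_j\|D_j\Psi\|^2-NB\|\Psi\|^2 .
$$

\begin{lemma}[Factorization]\label{lem:factor}
For any test function $\Psi=e^{-W}F$,
\begin{equation}\label{eq:factor}
	\cE[\Psi]=4\sum_j\int|\db_jF|^2e^{-2W}.
\end{equation}
If $Y=\emptyset$ and $F$ is smooth and symmetric on $\C^N$, then $\Psi=e^{-W}F$ lies in the form domain and satisfies \eqref{eq:factor} also in the following two cases: $F$ has compact support in $\Omega^N$; or $\Omega=\R^2$, $\Psi\in L^2$ and the right-hand side is finite.
\end{lemma}

\begin{proof}
We have $D_j=-i\nabla_j-\nabla_j^\perp W$, with $\Delta_jW=B$ where $\Pi\ne0$. Hence the two components of $D_j$ satisfy $i[D_{j,1},D_{j,2}]=-B$ and $D_{j,1}+iD_{j,2}=-2i\,e^{-W}\db_j\,e^{W}$. This gives \eqref{eq:factor} for test functions.

In the two other cases $\Psi$ is locally bounded and square-integrable. There are then symmetric cutoffs $\chi_n\in C_c^\infty(\{\Pi\ne0\})$ with $0\le\chi_n\le1$, $\chi_n\to1$ a.e.\ and $\int|\nabla\chi_n|^2|\Psi|^2\to0$. Indeed, one multiplies a cutoff at distance $n$ from the origin by logarithmic cutoffs in each $|z_j-z_k|$ at a sufficiently small scale. Now $\chi_n\Psi\to\Psi$ and $e^{-W}\db_j(\chi_nF)\to e^{-W}\db_jF$ in $L^2$, which proves the claim.
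\end{proof}

We pass to fermions by setting
\begin{equation}\label{eq:fermion}
	G:=\Pi e^{W}\Psi,\qquad \varphi_0:=\frac B2\sum_j|z_j|^2+(1-\alpha)\ln|\Pi|^2 .
\end{equation}
For a test function $\Psi$, the function $G$ is antisymmetric, smooth and compactly supported. Since $\Pi$ is holomorphic,
\begin{equation}\label{eq:fermion-form}
	\|\Psi\|^2=\int|G|^2e^{-\varphi_0},\qquad
	\frac{\cE[\Psi]}{2B}=\frac2B\sum_j\int|\db_jG|^2e^{-\varphi_0}.
\end{equation}
The last term of $\varphi_0$ is plurisubharmonic because $\alpha\le1$.

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Here $Y=\emptyset$. By Lemma~\ref{lem:factor}, $\cE\ge0$ and $\cE$ vanishes on $\cL_N$. The space $\cL_N$ is closed: since $e^{-\varphi_0}$ is locally bounded below, convergence in $\cL_N$ implies locally uniform convergence of $\Pi F$, and an antisymmetric entire function is $\Pi$ times a symmetric one.

We use H\"ormander's theorem \cite[Theorem~2.2.1$'$]{Hor} in the following form. If $\varphi-c\sum_j|z_j|^2$ is plurisubharmonic on $\C^N$, with $c>0$, and $\sum_jf_j\,d\bar z_j$ is $\db$-closed with $f_j\in L^2(e^{-\varphi})$, then the equations $\db_ju=f_j$ have a solution with $\int|u|^2e^{-\varphi}\le c^{-1}\sum_j\int|f_j|^2e^{-\varphi}$.

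Given a test function $\Psi$, apply this with $\varphi=\varphi_0$, $c=B/2$ and $f_j=\db_jG$. Antisymmetrizing $u$ preserves the equations and does not increase its norm. Then $G-u=\Pi F$ with $F$ entire and symmetric, and by \eqref{eq:fermion-form}
$$
	\dist(\Psi,\cL_N)^2\le\|\Psi-e^{-W}F\|^2=\int|u|^2e^{-\varphi_0}\le\frac{\cE[\Psi]}{2B}.
$$
The bound on the distance extends to the form domain. Hence the eigenspace is $\cL_N$, and $\cE\ge2B$ on its orthogonal complement.

Finally let $\Psi=e^{-W}\sum_j\bar z_j$. Averaging over simultaneous rotations shows that $\Psi\perp\cL_N$. The center of mass separates in the measure $e^{-2W}$, and $|\sum_jz_j|^2$ has mean $2N/B$. Thus \eqref{eq:factor} gives $\cE[\Psi]=2B\|\Psi\|^2$.
\end{proof}

\begin{proof}[Proof of the converse part of Theorem~\ref{thm:exclusion}]
By magnetic translation invariance we may center the disk at the origin. Let $d:=M_N((1-\eps)\Phi)-N$. If $d<0$ there is nothing to prove. Otherwise $S:=d+\alpha(N-1)$ satisfies $S+1\le(1-\eps)\Phi$, and $N\le1+\Phi/\alpha$. Consider the functions $\Psi$ of the form \eqref{eq:LLL} with $F$ a symmetric polynomial of degree at most $d$ in each variable. They form a space of dimension $\binom{N+d}{N}$.

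Fix $z_2,\ldots,z_N$ and let $g(z):=|F(z,z_2,\ldots,z_N)|^2\prod_{k\ge2}|z-z_k|^{2\alpha}$. The function
$$
	|\xi|^{2S}g(1/\xi)=|\xi^dF(1/\xi,z_2,\ldots,z_N)|^2\prod_{k\ge2}|1-z_k\xi|^{2\alpha}
$$
is subharmonic on $\C$, so $r^{-2S}$ times the mean of $g$ over $|z|=r$ is non-increasing in $r$. For normalized $\Psi$, the probability density of $t=B|z_1|^2/2$ is therefore a non-increasing function times $t^Se^{-t}$. By Chebyshev's integral inequality the expectation of $e^{\theta t}$ is at most $(1-\theta)^{-S-1}$ for $0<\theta<1$. Choosing $\theta$ small we get, for some $c=c(\eps)>0$,
$$
	\operatorname{Prob}\bigl(t\ge(1-\eps/2)\Phi\bigr)\le(1-\theta)^{-(1-\eps)\Phi}e^{-\theta(1-\eps/2)\Phi}\le e^{-2c\Phi}.
$$
For large $\Phi$ there is $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$, $|\nabla\chi|^2\le B$, and $\chi=1$ where $B|z|^2/2\le(1-\eps/2)\Phi$. By Lemma~\ref{lem:factor}, $\tilde\Psi:=\Psi\prod_j\chi(z_j)$ is in the form domain and
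$$
	\|\tilde\Psi\|^2\ge1-Ne^{-2c\Phi},\qquad \cE[\tilde\Psi]\le BNe^{-2c\Phi}.
$$
The min-max principle completes the proof.
\end{proof}

We shall also need the diamagnetic inequality. The vector potential is smooth on $\Omega^N\setminus\{\Pi=0\}$, so the Feynman--Kac--It\^o formula with Dirichlet conditions \cite{SimF} applies. It shows that the modulus of the kernel of $e^{-tH_N(\Omega;Y)}$ is at most the heat kernel of $N$ free Dirichlet bosons in $\Omega$. For bounded $\Omega$, let $Z^0_N(t,\Omega)$ be their partition function. As $\Tr e^{t\Delta_\Omega}\le|\Omega|/(4\pi t)$, we have for $0\le q\le1/2$
\begin{equation}\label{eq:bose}
	\Tr e^{-tH_N(\Omega;Y)}\le Z_N^0(t,\Omega),\qquad
	\sum_{N\ge0}q^NZ_N^0(t,\Omega)=\exp\sum_{k\ge1}\frac{q^k}{k}\Tr e^{kt\Delta_\Omega}\le e^{q|\Omega|/(2\pi t)} .
\end{equation}
In particular $H_N(\Omega;Y)$ has discrete spectrum.

\section{A Pauli principle for plurisubharmonic weights}\label{sec:pauli}

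In this section we work with smooth weights on a product of Riemann spheres, where no questions of operator domains arise.

Call a function on $\C^N$ \emph{regular} if it extends smoothly to $(\C\cup\{\infty\})^N$. For $\bd\in\Z^N$ let $\cS_\bd$ be the space of smooth sections of $\mathcal O(d_1)\boxtimes\dots\boxtimes\mathcal O(d_N)$. Concretely, $G\in C^\infty(\C^N)$ belongs to $\cS_\bd$ if, for every set $J$ of indices, $G\prod_{j\in J}z_j^{-d_j}$ extends to a smooth function of the variables $1/z_j$, $j\in J$, and $z_k$, $k\notin J$. The holomorphic elements of $\cS_\bd$ are the polynomials of degree at most $d_j$ in $z_j$.

An \emph{area density} is a function $m>0$ on $\C$ such that $\ln m+2\ln(1+|z|^2)$ is regular. We fix one and write $m_j=m(z_j)$. A real function $\varphi$ is an \emph{admissible weight of degree} $\bd$ if $\varphi-\sum_j(d_j+2)\ln(1+|z_j|^2)$ is regular and
\begin{equation}\label{eq:levi}
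	\sum_{j,k}(\partial_j\db_k\varphi)\,\gamma_j\bar\gamma_k\ \ge\ \sum_jm_j|\gamma_j|^2\qquad\text{for all }\gamma\in\C^N .
\end{equation}
For any weight, admissible or not, put
$$
	\|G\|_\varphi^2:=\int_{\C^N}|G|^2e^{-\varphi},\qquad
	\cQ_\varphi[G]:=\sum_j\int_{\C^N}\frac{|\db_jG|^2}{m_j}\,e^{-\varphi}.
$$
Let $\varphi$ be admissible of degree $\bd$ and $G\in\cS_\bd$. With $\be_j$ the $j$th unit vector, we set
$$
	g_j:=\frac{\db_jG}{m_j}\in\cS_{\bd+2\be_j},\qquad
	\varphi^{(j)}:=\varphi-\ln m_j,\qquad
	\delta_j:=\partial_j-\partial_j\varphi .
$$
Then $\cQ_\varphi[G]=\sum_j\|g_j\|^2_{\varphi^{(j)}}$, and the operator of this form is the Kodaira Laplacian $\Box_\varphi G=-\sum_j\delta_jg_j$. It is elliptic on a compact manifold, so it has discrete spectrum and an orthonormal basis of eigenfunctions in $\cS_\bd$. It commutes with every permutation that preserves $\varphi$.

\begin{lemma}[Bochner--Kodaira inequality]\label{lem:bochner}
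If $\varphi$ is admissible of degree $\bd$ and $G\in\cS_\bd$, then
$$
	\|\Box_\varphi G\|_\varphi^2\ \ge\ \cQ_\varphi[G]+\sum_j\cQ_{\varphi^{(j)}}[g_j].
$$
In particular, if $G$ is a linear combination of eigenfunctions with eigenvalues at most $E$, then
\begin{equation}\label{eq:descent}
	\sum_j\cQ_{\varphi^{(j)}}[g_j]\ \le\ (E-1)\sum_j\|g_j\|^2_{\varphi^{(j)}} .
\end{equation}
\end{lemma}

\begin{proof}
Since $[\delta_j,\db_k]=\partial_j\db_k\varphi$, two integrations by parts give
$$
	\int\delta_jg_j\,\overline{\delta_kg_k}\,e^{-\varphi}
	=\int(\partial_j\db_k\varphi)\,g_j\bar g_k\,e^{-\varphi}+\int\db_kg_j\,\overline{\db_jg_k}\,e^{-\varphi}.
$$
There are no boundary terms: by the growth conditions, the boundary integrands are $O(|z|^{-2})$ in the variable of integration and $O(|z|^{-4})$ in each of the others. Now sum over $j$ and $k$. By \eqref{eq:levi} the first terms add up to at least $\cQ_\varphi[G]$. Since $m_j\db_kg_j=m_k\db_jg_k$, the second terms add up to
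$$
	\sum_{j,k}\int\frac{m_j}{m_k}|\db_kg_j|^2e^{-\varphi}=\sum_j\cQ_{\varphi^{(j)}}[g_j].
$$
For \eqref{eq:descent}, use that $\|\Box_\varphi G\|^2_\varphi\le E\,\cQ_\varphi[G]$.
\end{proof}

\begin{theorem}[Weighted Pauli principle]\label{thm:pauli}
Let $M\ge0$ be an integer and let $\varphi$ be a symmetric admissible weight of degree $(M-1,\ldots,M-1)$. Consider $\Box_\varphi$ on antisymmetric functions.
\begin{enumerate}
\item[(a)] Its kernel has dimension $\binom MN$, and its non-zero eigenvalues are at least $1$.
\item[(b)] $\Box_\varphi\ge N-M$.
\item[(c)] Suppose that $-\ln m$ is subharmonic. If $\tau,w>0$ and $v:=1+1/w$ satisfy $N(M+2)\,v\,e^{-\tau}\le1/2$, then $\Tr e^{-\tau\Box_\varphi}\le2v^Mw^N$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) The kernel consists of the antisymmetric polynomials of degree less than $M$ in each variable. If $G$ is an eigenfunction with eigenvalue $E>0$, then some $g_j$ is non-zero, and \eqref{eq:descent} gives $E\ge1$.

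(b) We use induction on $N$, with $M$ and $m$ fixed and $\varphi$ arbitrary. For $N\le M$ the claim is trivial, and for $N=M+1$ it follows from (a). Let $N\ge M+2$ and let $G$ be a ground state, with eigenvalue $E$. By (a) we have $E>0$. By symmetry all indices $j$ contribute equally to \eqref{eq:descent}, so $g_N\ne0$ and
$$
	\cQ_{\varphi^{(N)}}[g_N]\le(E-1)\|g_N\|^2_{\varphi^{(N)}} .
$$
Fix $z_N\in\C$. In the other $N-1$ variables, $g_N$ is an antisymmetric smooth section of degree $(M-1,\ldots,M-1)$. The weight $\varphi(\,\cdot\,,z_N)$ is symmetric and admissible of the same degree, since \eqref{eq:levi} may be restricted to $\gamma_N=0$. We apply the induction hypothesis, integrate against $m(z_N)\,d\bx_N$, and drop the non-negative term containing $\db_Ng_N$. The result is
$$
	\cQ_{\varphi^{(N)}}[g_N]\ge(N-1-M)\|g_N\|^2_{\varphi^{(N)}},
$$
and hence $E\ge N-M$.

(c) For a multi-index $\bq\in\{0,1,\ldots\}^N$ let $\varphi_\bq:=\varphi-\sum_jq_j\ln m_j$. Since $-\ln m$ is subharmonic, this weight is admissible, of degree $(M-1+2q_j)_j$. Consider $\Box_{\varphi_\bq}$ on functions that are antisymmetric in the variables with $q_j=0$. Let $\cN_\bq(E)$ be the number of its eigenvalues that are at most $E$, so that $\cN_\bq(E)=0$ for $E<0$.

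The map $G\mapsto(g_1,\ldots,g_N)$ is injective on the span of the eigenfunctions with eigenvalues in $(0,E]$, and $g_j$ has the symmetry required for the index $\bq+\be_j$. By \eqref{eq:descent} and the min-max principle for the direct sum of these $N$ operators,
$$
	\cN_\bq(E)\le\cN_\bq(0)+\sum_{j=1}^N\cN_{\bq+\be_j}(E-1),\qquad E\ge0 .
$$
Iterating, we obtain
\begin{equation}\label{eq:counting}
	\cN_{\mathbf 0}(E)\le\sum_{r=0}^{\lfloor E\rfloor}N^r\max_{|\bq|=r}\cN_\bq(0).
\end{equation}
Let $|\bq|=\sum_jq_j=r$, and let $k\le r$ be the number of non-zero entries of $\bq$. Counting polynomials gives
$$
	\cN_\bq(0)=\binom{M}{N-k}\prod_{j:\,q_j>0}(M+2q_j)\le v^Mw^{N-k}(M+2)^r\le v^Mw^N\bigl((M+2)v\bigr)^r .
$$
Here we used the binomial theorem for $(1+1/w)^M$, the inequality $M+2q\le(M+2)^q$ for integers $q\ge1$, and $1/w\le v$. Inserting \eqref{eq:counting} into $\Tr e^{-\tau\Box_\varphi}=\tau\int_0^\infty e^{-\tau E}\cN_{\mathbf 0}(E)\,dE$, we conclude that
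$$
	\Tr e^{-\tau\Box_\varphi}\le v^Mw^N\sum_{r\ge0}\bigl(N(M+2)\,v\,e^{-\tau}\bigr)^r\le2v^Mw^N ,
$$
as claimed.
\end{proof}

The bounds of Theorem~\ref{thm:pauli} do not depend on the weight. This is what allows us to pass to point fluxes.

\section{Local exclusion}\label{sec:local}

We now embed the container in a sphere of slightly larger area. Below, $\lambda_k$ denotes the $k$th eigenvalue of an operator, and $\Box_\varphi$ acts on antisymmetric functions.

\begin{lemma}[Comparison with the sphere]\label{lem:comparison}
Let $U$ be a bounded simply connected domain, $N\ge1$, and $Y\subset U$ a set of $n$ points. Suppose that an injective holomorphic map $f\colon U\to\C$, an area density $m$ and an integer $M\ge0$ satisfy
\begin{equation}\label{eq:embedding}
	m(f(z))|f'(z)|^2=\frac B2\ \text{ on }U,\qquad
	\frac1\pi\int_\C m=M+1-(1-\alpha)(N+n-1).
\end{equation}
Then there are symmetric admissible weights $\psi_\eta$, $\eta>0$, of degree $(M-1,\ldots,M-1)$ such that, for every $k$,
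$$
	\lambda_k\bigl(H_N(U;Y)\bigr)\ \ge\ NB+2B\,\limsup_{\eta\to0}\lambda_k(\Box_{\psi_\eta}).
$$
\end{lemma}

\begin{proof}
Let $u(\xi):=\pi^{-1}\int\ln|\xi-\xi'|^2\,m(\xi')\,d^2\xi'$, so that $\partial\db u=m$. The function $u-(\pi^{-1}\int m)\ln(1+|\xi|^2)$ is bounded and its spherical Laplacian is regular, so it is itself regular. For $\eta\ge0$ put
\begin{align*}
	l_\eta(\xi,\xi')&:=\ln\bigl(|\xi-\xi'|^2+\eta(1+|\xi|^2)(1+|\xi'|^2)\bigr),\\
	\psi_\eta(\xi_1,\ldots,\xi_N)&:=\sum_ju(\xi_j)+(1-\alpha)\Bigl(\sum_{j<k}l_\eta(\xi_j,\xi_k)+\sum_j\sum_{y\in Y}l_\eta(\xi_j,f(y))\Bigr).
\end{align*}
The function $l_\eta$ is the logarithm of a sum of squared moduli of polynomials, hence plurisubharmonic. For $\eta>0$ it differs from $\ln(1+|\xi|^2)+\ln(1+|\xi'|^2)$ by a regular function. Each variable occurs in $N+n-1$ such terms, so by \eqref{eq:embedding} the weight $\psi_\eta$ is admissible of the stated degree.

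Recall $\varphi_0$ from \eqref{eq:fermion}. The function $u(f(z))-B|z|^2/2$ is harmonic on $U$, and $(f(z)-f(z'))/(z-z')$ is holomorphic without zeros on $U^2$. Therefore
$$
	\psi_0(f(z_1),\ldots,f(z_N))-\varphi_0(z_1,\ldots,z_N)
$$
extends to a symmetric pluriharmonic function on $U^N$. As $U^N$ is simply connected, it equals $2\operatorname{Re}h$ for a holomorphic $h$, which we may symmetrize. Given a test function $\Psi$, with $G$ as in \eqref{eq:fermion}, define $\tilde G$ by
$$
	\tilde G(f(z_1),\ldots,f(z_N))\prod_jf'(z_j)=e^{h}\,G(z_1,\ldots,z_N),
$$
and extend it by zero. It is antisymmetric, smooth and compactly supported. A change of variables in \eqref{eq:fermion-form} gives
$$
	\|\tilde G\|_{\psi_0}^2=\|\Psi\|^2,\qquad \cQ_{\psi_0}[\tilde G]=\frac{\cE[\Psi]}{2B}.
$$
When $\Psi$ ranges over a $k$-dimensional space of test functions, the supports of the $\tilde G$ lie in a fixed compact set on which $\psi_\eta\to\psi_0$ uniformly. Thus the maximum of $\cE[\Psi]/\|\Psi\|^2$ over this space is at least $2B\limsup_{\eta\to0}\lambda_k(\Box_{\psi_\eta})$. Since the test functions are a form core, the lemma follows from the min-max principle.
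\end{proof}

\begin{lemma}[Local exclusion --- energy]\label{lem:energy}
Let $\Omega$ be a bounded simply connected domain, $N\ge1$, $Y\subset\Omega$ a set of $n$ points, and $M:=M_{N+n}(\Phi)$. Then
$$
	H_N(\Omega;Y)-NB\ \ge\ 2B(N-M)_+\ \ge\ 2B(\alpha N-\Phi-n)_+,
$$
and $H_N(\Omega;Y)$ has at most $\binom MN$ eigenvalues strictly below $(N+2)B$.
\end{lemma}

\begin{proof}
By the Riemann mapping theorem, $\Omega$ is exhausted by simply connected domains $U\Subset\Omega$ containing $Y$. Every finite-dimensional space of test functions is supported in one such $U^N$, so it suffices to prove the statements for $H_N(U;Y)$, with the same $M$. We have
$$
	\frac{B|\overline U|}{2\pi}\le\Phi<M+1-(1-\alpha)(N+n-1).
$$
Hence there is an area density $m$ satisfying \eqref{eq:embedding} with $f(z)=z$. Now apply Lemma~\ref{lem:comparison} and Theorem~\ref{thm:pauli}(a),(b), and note that $M\le\Phi+(1-\alpha)N+n$.
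\end{proof}

The case $Y=\emptyset$ completes the proof of Theorem~\ref{thm:exclusion}. To use Theorem~\ref{thm:pauli}(c) we need a sphere of non-negative curvature that is almost filled by the container. We obtain it by rolling a long rectangle into a cylinder and closing the ends.

\begin{lemma}[Local exclusion --- partition function]\label{lem:trace}
Let $B=1$, let $\Omega$ be a translate of $(0,\ell')\times(0,\ell)$, let $N\ge1$, and let $Y\subset\Omega$ be a set of $n$ points. Put $M:=M_{N+n}(\Phi+\ell^2)$. If $\beta,w>0$ and $v=1+1/w$ satisfy $N(M+2)\,v\,e^{-2\beta}\le1/2$, then
$$
	\Tr e^{-\beta(H_N(\Omega;Y)-N)}\le2v^Mw^N .
$$
\end{lemma}

\begin{proof}
Let $z_0$ be the lower left corner of $\Omega$ and $f(z):=e^{2\pi(z-z_0)/\ell}$, which is injective on $\Omega$. Fix a smooth convex function $\kappa$ with $\kappa(t)=0$ for $t\le0$ and $\kappa(t)=2t-1$ for $t\ge1$. For $T\ge2\pi\ell'/\ell$ set
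$$
	m(\xi):=\frac{\ell^2}{8\pi^2}\exp\bigl(-2t-\kappa(-t)-\kappa(t-T)\bigr),\qquad t=\ln|\xi| .
$$
This function is constant near $0$ and a multiple of $|\xi|^{-4}$ near infinity, so it is an area density. Since $-\ln m$ is convex in $t$, it is subharmonic. On $f(\Omega)$ we have $0<t<T$, which gives the first condition in \eqref{eq:embedding}. Finally,
$$
	\frac1\pi\int_\C m=\frac{\ell^2}{4\pi^2}(T+c_0),\qquad c_0:=2\int_0^\infty e^{-\kappa(t)}\,dt<3 .
$$
By varying $T$ this takes every value larger than $\Phi+\ell^2$, so the second condition in \eqref{eq:embedding} can be met as well. The claim follows from Lemma~\ref{lem:comparison}, Fatou's lemma, and Theorem~\ref{thm:pauli}(c) with $\tau=2\beta$.
\end{proof}

\section{Application to the homogeneous anyon gas}\label{sec:gas}

From now on $0<\alpha\le1$.

\subsection{Decoupling and the ground state}\label{sec:decoupling}

Anyons confined to disjoint convex sets do not feel each other's fluxes; compare \cite{LSe}.

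\begin{lemma}[Decoupling]\label{lem:decoupling}
Let $\Omega_1,\ldots,\Omega_r$ be disjoint bounded convex open sets, let $Y$ be finite, and let $N=\sum_aN_a$. Consider $\sum_jD_j^2$ on smooth functions with compact support in $\prod_a\Omega_a^{N_a}\setminus\{\Pi=0\}$ that are symmetric within each group of variables. Its Friedrichs extension is unitarily equivalent to $\sum_aH_{N_a}(\Omega_a;Y\cap\Omega_a)$, acting on the tensor product.
\end{lemma}

\begin{proof}
For $a<b$ the convex open set $\Omega_a-\Omega_b$ does not contain $0$, and so carries a smooth branch of $\arg$. The same is true of $\Omega_a-y$ for $y\in Y\setminus\Omega_a$. Multiply by $e^{-i\alpha\arg(z_j-z_k)}$ for each $j$ in group $a$ and $k$ in group $b>a$, and by $e^{-i\alpha\arg(z_j-y)}$ for each $j$ in group $a$ and $y\in Y\setminus\Omega_a$. This preserves the symmetry and removes the corresponding terms from the vector potential.
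\end{proof}

If $Y=\emptyset$ and all $\Omega_a\subseteq\Omega$, then the functions in the lemma become test functions on $\Omega$ upon symmetrization, with the same Rayleigh quotient. Different occupation numbers give disjoint supports. By the min-max principle,
\begin{equation}\label{eq:superadditive}
	E_N(\Omega)\le\sum_aE_{N_a}(\Omega_a),\qquad \Xi(\Omega)\ge\prod_a\Xi(\Omega_a).
\end{equation}
In particular $\ln\Xi(Q_L)\ge\lfloor L/l\rfloor^2\ln\Xi(Q_l)$ for $L\ge l$. The limit defining $P$ therefore exists and equals the supremum over $L$. It is convex in $\mu$.

\begin{proof}[Proof of Theorem~\ref{thm:plateau}]
Let $\Phi=BL^2/(2\pi)$. The lower bounds on $E_N(Q_L)/N$ follow from \eqref{eq:exclusion}. Suppose that $\nu<1/\alpha$, and choose $\eps\in(0,1)$ with $\alpha\nu<(1-\eps)^2$. By Vitali's covering theorem, the unit square contains finitely many disjoint disks of total area at least $1-\eps$. Dilate them by $L$ and call their fluxes $\Phi_a$. For large $L$ we can write $N=\sum_aN_a$ with $\alpha N_a+1\le(1-\eps)\Phi_a$, which implies $M_{N_a}((1-\eps)\Phi_a)\ge N_a$. The converse part of Theorem~\ref{thm:exclusion} and \eqref{eq:superadditive} give $E_N(Q_L)\le NB+o(1)$.

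Now let $B<\mu<(1+2\alpha)B$ and $c:=\min\{\mu-B,\,(1+2\alpha)B-\mu\}$. By \eqref{eq:exclusion},
$$
	E_N(Q_L)-\mu N\ \ge\ -(\mu-B)\Phi/\alpha+c\,|N-\Phi/\alpha|\qquad\text{for all }N .
$$
On the other hand, letting $\nu\uparrow1/\alpha$ in the first part shows that the minimum of the left-hand side is at most $-(\mu-B)\Phi/\alpha+o(\Phi)$. Hence $N_L=\Phi/\alpha+o(\Phi)$, which is \eqref{eq:plateau}.
\end{proof}

\begin{proof}[Proof of the lower bound in \eqref{eq:pressure}]
Fix $\beta$, $\mu$ and $\eps\in(0,1)$, and let $w=w(s)$. In a disk $\Omega$ with flux $\Phi\to\infty$, take $N=\lfloor(1-\eps)\Phi/(w+\alpha)\rfloor$. Then $M_N((1-\eps)\Phi)=(1+w)N+O(1)$. The converse part of Theorem~\ref{thm:exclusion}, Stirling's formula and \eqref{eq:wu} give
$$
	\ln\Xi(\Omega)\ge N\bigl(s+(1+w)\ln(1+w)-w\ln w\bigr)-o(\Phi)=(1-\eps)\Phi\,\cP(s)-o(\Phi).
$$
Packing $Q_L$ with disks as above and using \eqref{eq:superadditive}, we find $2\pi\beta P/B\ge(1-\eps)^2\cP(s)$. Now let $\eps\to0$.
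\end{proof}

\subsection{A single cell}

Lemma~\ref{lem:trace} does not apply to an arbitrarily large container at fixed temperature, but it does apply to cells whose size is exponential in $\beta$. By scaling we assume from now on that $B=1$, so that $s=\beta(\mu-1)$. Constants $C$, and the meaning of ``large $\beta$'', depend only on $\alpha$ and $\delta$. Put
$$
	\ell:=e^{3\delta\beta/10},
$$
and let $R$ be any translate of $(0,\ell^2)\times(0,\ell)$. Its flux is $\Phi_R=\ell^3/(2\pi)$.

\begin{lemma}\label{lem:cell}
For large $\beta$, all $s\le2\alpha(1-\delta)\beta+1$ and all finite sets $Y\subset R$,
$$
	\ln\Xi(R;Y)\ \le\ \Phi_R\,\cP(s)+3\beta\ell^2+3\beta|Y| .
$$
\end{lemma}

\begin{proof}
Let $n=|Y|$, $w=w(s)$ and $v=1+1/w=e^{\cP(s)}$. Write $\Xi(R;Y)=\sum_Ne^{sN}Z_N$, with $Z_N:=\Tr e^{-\beta(H_N(R;Y)-N)}$. Equation \eqref{eq:wu} says that $e^swv^{1-\alpha}=1$. Equivalently $e^s=v^\alpha-v^{\alpha-1}$, which is at least $v^\alpha-1$. For large $\beta$ it follows that
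$$
	v\le Ce^{2(1-\delta)\beta}\le e^{2\beta}.
$$

Suppose first that $N+n\le3\beta\Phi_R$. With $M$ as in Lemma~\ref{lem:trace},
$$
	N(M+2)\,v\,e^{-2\beta}\le C\beta^2\ell^6e^{-2\delta\beta}=C\beta^2e^{-\delta\beta/5}\le1/2 .
$$
Since $M\le\Phi_R+\ell^2+n+(1-\alpha)N$, that lemma yields
\begin{equation}\label{eq:few}
	e^{sN}Z_N\le2v^{\Phi_R+\ell^2+n}\bigl(e^swv^{1-\alpha}\bigr)^N\le2v^{\Phi_R}e^{2\beta(\ell^2+n)} .
\end{equation}

Suppose next that $N+n>3\beta\Phi_R$. By \eqref{eq:bose} with $t=1$ and $q=1/2$, we have $\Tr e^{-(H_N(R;Y)-N)}\le e^{2N+\Phi_R}$. Combining this with Lemma~\ref{lem:energy},
$$
	e^{sN}Z_N\le\exp\bigl(sN+2N+\Phi_R-2(\beta-1)(\alpha N-\Phi_R-n)\bigr).
$$
The coefficient of $N$ in the exponent is at most $5-2\alpha\delta\beta$, which is less than $-2$ for large $\beta$. Therefore
\begin{equation}\label{eq:many}
	e^{sN}Z_N\le e^{-2N+2\beta\Phi_R+2\beta n}\le e^{-N+3\beta n},
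\end{equation}
where the last step uses $N>3\beta\Phi_R-n$.

The final bounds in \eqref{eq:few} and \eqref{eq:many} hold trivially for $N=0$. Summing over $N$ gives
$$
	\Xi(R;Y)\le(6\beta\Phi_R+4)\,v^{\Phi_R}e^{2\beta\ell^2+3\beta n},
$$
and the prefactor is at most $e^{\beta\ell^2}$ for large $\beta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:eos}}

It remains to prove the upper bound in \eqref{eq:pressure} and to deduce \eqref{eq:density}. A smooth localization into cells leaves some particles near the walls, and these still braid with the particles inside. We treat them as fixed fluxes and pay for them with a potential of small mean.

\medskip\noindent\textbf{Step 1: Averaging.}
Tile the plane by translates $R_a$, $a\ge1$, of $R$. Let $\vartheta\colon\R^2\to[0,\pi/2]$ be smooth and periodic with respect to the tiling. We take $\vartheta=0$ near the walls of the cells, $\vartheta=\pi/2$ at distance at least $1$ from them, and $|\nabla\vartheta|\le C$. Put
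$$
	\chi_0:=\cos\vartheta,\qquad \chi_a:=\mathbf 1_{R_a}\sin\vartheta,\qquad V:=7\chi_0^2+|\nabla\vartheta|^2 .
$$
Then $\sum_{a\ge0}\chi_a^2=1$ and $\sum_{a\ge0}|\nabla\chi_a|^2=|\nabla\vartheta|^2$, and the mean value of $V$ satisfies $\overline V\le C/\ell$. Set $\mu':=\mu+\overline V$ and $s':=s+\beta\overline V$. For large $\beta$ we have $s'\le2\alpha(1-\delta)\beta+1$ and $\mu'\le3$.

Let $\hat V:=\sum_jV(\bx_j)$. In any normalized $N$-particle state, the average of $\langle\hat V\rangle$ over translations of the tiling is $N\overline V$. Applying Jensen's inequality to each eigenfunction of $H_N(Q_L)$, we see that $\Xi(Q_L)$ is at most the average over translations of
$$
	\Xi':=\sum_Ne^{\beta\mu'N}\Tr e^{-\beta(H_N(Q_L)+\hat V)} .
$$
We bound $\Xi'$ uniformly in the translation. Let $R_1,\ldots,R_r$ be the cells that meet $Q_L$, so that $r=(1+o(1))L^2/\ell^3$ as $L\to\infty$.

\medskip\noindent\textbf{Step 2: Localization.}
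For $\bN=(N_0,\ldots,N_r)$ with sum $N$, divide the particles into consecutive groups of these sizes, and let $a(j)$ be the group of particle $j$. Let $H_\bN$ be the Friedrichs extension of $\sum_jD_j^2$ on $Q_L^{N_0}\times\prod_{a\ge1}R_a^{N_a}$, with the diagonals removed and with symmetry within each group. For a test function $\Psi$ on $Q_L$ put
$$
	\Psi_\bN:=\Bigl(\frac{N!}{N_0!\cdots N_r!}\Bigr)^{1/2}\,\Psi\prod_j\chi_{a(j)}(\bx_j).
$$
The symmetry of $\Psi$ and the IMS localization formula give $\sum_\bN\|\Psi_\bN\|^2=\|\Psi\|^2$ and
$$
	\sum_\bN\bigl\langle\Psi_\bN,(H_\bN+7N_0)\Psi_\bN\bigr\rangle=\bigl\langle\Psi,(H_N(Q_L)+\hat V)\Psi\bigr\rangle .
$$
By the min-max principle,
\begin{equation}\label{eq:localized}
	\Xi'\le\sum_{N_0,\ldots,N_r\ge0}e^{\beta\mu'N-7\beta N_0}\Tr e^{-\beta H_\bN}.
\end{equation}

\medskip\noindent\textbf{Step 3: Freezing the particles at the walls.}
Write $\sy$ for the positions in group $0$ and $\sx$ for all other positions. Let $A$ be the kinetic energy of group $0$, that is, the direct integral over $\sx$ of $H_{N_0}(Q_L;\sx)$. Let $A'$ be the kinetic energy of the other groups, that is, the direct integral over $\sy$ of the operator $A'(\sy)$ of Lemma~\ref{lem:decoupling} with fixed fluxes at $\sy$. The form of $H_\bN$ is a restriction of the form sum of $A$ and $A'$. The Golden--Thompson inequality \cite[Chapter~8]{SimT}, which holds for form sums by Kato's product formula \cite{Kat}, therefore gives
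$$
	\Tr e^{-\beta H_\bN}\le\bigl\|e^{-\beta A/2}e^{-\beta A'/2}\bigr\|^2_{\mathrm{HS}} .
$$
The operator on the right has the kernel $K_\sx(\sy,\sy')K'_{\sy'}(\sx,\sx')$, where $K_\sx$ and $K'_{\sy'}$ are the heat kernels of the fibers at time $\beta/2$. By the diamagnetic inequality, $|K_\sx|$ is at most the free bosonic kernel $K^0$, which does not depend on $\sx$. Integrating over $\sx$ and $\sx'$ and using Lemma~\ref{lem:decoupling}, we get
$$
	\Tr e^{-\beta H_\bN}\le\iint K^0(\sy,\sy')^2\prod_{a=1}^r\Tr e^{-\beta H_{N_a}(R_a;\,\sy'\cap R_a)}\,d\sy\,d\sy' .
$$
Insert this in \eqref{eq:localized}, and sum over $N_1,\ldots,N_r$ under the integral. This produces $\prod_a\Xi(R_a;\sy'\cap R_a)$ at chemical potential $\mu'$. Each point of $\sy'$ lies in at most one cell, and $\iint(K^0)^2=Z^0_{N_0}(\beta,Q_L)$. Lemma~\ref{lem:cell} thus yields
$$
	\Xi'\le e^{r(\Phi_R\cP(s')+3\beta\ell^2)}\sum_{N_0\ge0}e^{\beta(\mu'-4)N_0}Z^0_{N_0}(\beta,Q_L).
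$$
Since $\mu'\le3$, the last sum is at most $\exp(L^2e^{-\beta})$ by \eqref{eq:bose}. Letting $L\to\infty$ and using \eqref{eq:wu-der}, we arrive at
$$
	2\pi\beta P(\beta,\mu)\le\cP(s')+\frac{6\pi\beta}{\ell}+2\pi e^{-\beta}\le\cP(s)+C\beta e^{-3\delta\beta/10}.
$$
For large $\beta$ the error is at most $e^{-\delta\beta/4}$. This proves \eqref{eq:pressure}.

\medskip\noindent\textbf{Step 4: The density.}
Regard $p:=2\pi\beta P$ as a convex function of $s$. Then $2\pi\bar\varrho$ is a one-sided derivative of $p$. Put $h:=e^{-\delta\beta/10}$. For large $\beta$, the bound \eqref{eq:pressure} with $4\delta/5$ in place of $\delta$ shows that $0\le p-\cP\le h^2$ on $[s-h,s+h]$. By convexity and \eqref{eq:wu-der},
$$
	2\pi\bar\varrho\le\frac{p(s+h)-p(s)}{h}\le\cP'(s)+\frac{h}{2\alpha^2}+h .
$$
The backward difference quotient gives the corresponding lower bound. This proves \eqref{eq:density} and completes the proof of Theorem~\ref{thm:eos}. \qed

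\end{document}
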